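\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}

\title[Central configurations in arbitrary dimension]{Finiteness and continua of central configurations with positive masses in arbitrary dimension}
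\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the potential $r^{-\alpha}$, $\alpha>0$, has finitely many central configurations up to similarity, for every number of bodies, all positive masses and every dimension, if and only if $\alpha$ is irrational. For rational $\alpha$, and in particular for the Newtonian potential, $n$ equal masses have a continuum of central configurations in $\R^{n-1}$ whenever $n$ is large enough. For each fixed $n$, finiteness fails for at most finitely many $\alpha$. The finiteness proof uses differential algebra. The continua are obtained from a positivity theorem for rational functions and a construction of symmetric matrices with prescribed entries.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:1}

Consider $n$ point masses $m_1,\ldots,m_n>0$ at distinct positions $q_1,\ldots,q_n\in\R^D$, attracting each other through a potential proportional to $r^{-\alpha}$, where $\alpha>0$. They move according to
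\[
\ddot q_i=\sum_{j\ne i}m_j\frac{q_j-q_i}{|q_j-q_i|^{\alpha+2}},\qquad i=1,\ldots,n.
\]
Newton's law is the case $\alpha=1$. Let $M$ be the total mass and $C$ the center of mass. The configuration is \emph{central} if, for some $\lambda>0$,
\begin{equation}\label{eq:cc}
\sum_{j\ne i}m_j\frac{q_i-q_j}{|q_i-q_j|^{\alpha+2}}=\lambda(q_i-C),\qquad i=1,\ldots,n.
\end{equation}
Such configurations give homothetic motions in every dimension and rigid rotations in even dimensions; see \cite{AC} for the theory with arbitrary $D$. We count labeled configurations up to isometries and dilations. Since $n$ points span at most $n-1$ dimensions, the case $D=n-1$ contains all the others.

The finiteness problem of Chazy and Wintner \cite{Chazy,Wintner} asks whether each system of positive masses has only finitely many central configurations. The case $\alpha=1$, $D=2$ is Smale's sixth problem \cite{Smale}. For the Newtonian potential, Hampton and Moeckel \cite{HM} settled four bodies, and Albouy and Kaloshin \cite{AK} settled five bodies in the plane outside a set of masses of codimension two. Moeckel \cite{Moeckel} proved finiteness of the configurations of dimension $n-2$ for generic masses. The starting point of this paper is the following theorem, whose first assertion was also proved by Tomar \cite{Tomar5} and by Chen and Tong \cite{CT}.

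\begin{theorem}[K.~Liu and Y.~Liu \cite{LL}]\label{thm:LL}
Let $\alpha=1$. Any five positive masses have finitely many similarity classes of planar central configurations. Each class is isolated among the complex solutions, modulo the symmetries.
\end{theorem}

The same authors treated five bodies in space \cite{LLspace}, so Newtonian finiteness holds for five bodies in all dimensions. In the plane, Tomar \cite{Tomar6} has since given a computer-assisted proof for six arbitrary positive masses, and finiteness for generic masses is now known for every $n$ \cite{LLgeneric}.

For general $\alpha$, the planar problem was studied by Hampton \cite{Hampton}, and Natrup, Wang and Wang \cite{NWW} bounded the number of nondegenerate planar configurations. The continua found so far lie outside the setting of \eqref{eq:cc}. That of Roberts \cite{Roberts} has a negative mass. Those of Nurowski \cite{Nurowski} have positive masses, but they come from spherical designs and need the polynomial potentials $r^4,r^6,\ldots$.

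We determine the exponents for which the conclusion of Theorem~\ref{thm:LL} extends to every number of bodies and every dimension.

\begin{theorem}[Main theorem]\label{thm:main}
Let $\alpha>0$.
\begin{enumerate}
\item[(i)] If $\alpha$ is irrational, then for every $n$ and all $m_1,\ldots,m_n>0$ the central configurations of all dimensions form finitely many similarity classes. Near each of them, the mutual distances are constant on the complex solutions of the normalized equations.
\item[(ii)] For every $n$ there are a finite set $\mathcal E_n\subset\Q$ and a number $C_n$ such that, if $\alpha\notin\mathcal E_n$, any $n$ positive masses have at most $C_n$ similarity classes of central configurations of all dimensions.
\item[(iii)] If $\alpha$ is rational, then for all sufficiently large $n$ the problem of $n$ equal masses has a continuum of pairwise nonsimilar central configurations in $\R^{n-1}$. For any given $k\ge1$ and all large $n$, there is such a continuum parametrized by a $k$-sphere.
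\end{enumerate}
\end{theorem}

Parts (i) and (ii) answer the analogue of Smale's question affirmatively, for each $n$ and with no exceptional masses, for all but finitely many exponents. Part (iii) with $\alpha=1$ shows that \emph{Newtonian finiteness for positive masses is false when the dimension is unrestricted}. The theorem does not decide the Newtonian problem in the plane or in $\R^3$, and it does not reprove Theorem~\ref{thm:LL}. The construction takes place in high dimension, and we give no numerical value for $n$.

Parts (i) and (ii) are proved in Section~\ref{sec:3}. The tools are two lemmas from Ax's work on Schanuel's conjecture \cite{Ax} and Wilkie's o-minimality theorem \cite{Wilkie}. Positivity of the masses enters through a Hermitian form attached to a Galois conjugate of $\alpha$.

For (iii), we write the equations as $\Omega B=0$, where $B$ is a Gram matrix and $\Omega$ is a stress matrix. If $1+\alpha/2=b/a$ with integers $a,b$, corresponding off-diagonal entries of $B$ and $\Omega$ must come from a pair $(g^a,g^{-b})$. Sections~\ref{sec:4}--\ref{sec:6} construct finitely many rational functions $g$, together with a family of solutions of $\Omega B=0$ whose entries have only the correct \emph{second moments}. Section~\ref{sec:7} shows that this is enough: after taking many copies, rescaling and applying a constant orthogonal change of basis, the entries themselves become correct. Section~\ref{sec:8} assembles the configurations.

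Several ingredients are borrowed. Lemma~\ref{lem:polya} rests on P\'olya's method \cite{Polya} and is close in spirit to the work of Einsiedler and Tuncel \cite{ET}. Order units and states are used as in \cite{BSS}. The ring $\cQ$ of Section~\ref{sec:4} is a version of the ring of deformed power sums of Sergeev and Veselov \cite{SV}. The quadratic forms in Section~\ref{sec:7.2} are used as in the construction of unbiased bases from Kerdock sets \cite{CCKS}.

\section{Basic setup}\label{sec:2}

\subsection{Gram and stress matrices}

Put $s_{ij}=(q_i-q_j)\cdot(q_i-q_j)$ and $w_{ij}=s_{ij}^{-1-\alpha/2}$. Since $M(q_i-C)=\sum_jm_j(q_i-q_j)$, equation \eqref{eq:cc} is equivalent to
\begin{equation}\label{eq:stress}
\sum_{j\ne i}m_im_j\,(w_{ij}-\lambda/M)(q_i-q_j)=0,\qquad i=1,\ldots,n.
\end{equation}
We call the equations \emph{normalized} when $\lambda=M$. This is achieved by a unique dilation, so similarity classes correspond bijectively to the vectors $(s_{ij})$ of normalized solutions. Near a real configuration we also allow $q_i\in\C^D$, with the bilinear scalar product and the principal branch of the power.

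\begin{lemma}\label{lem:gram}
Let $s_0$ and $s_{ij}=s_{ji}$, $1\le i\ne j\le n$, be positive numbers, and let $w_0$ and $w_{ij}$ be their powers with exponent $-1-\alpha/2$. Define symmetric matrices by
\[
\mathbf B_{ij}=s_0-s_{ij},\quad \mathbf\Omega_{ij}=w_{ij}-w_0\quad(i\ne j),\qquad
\mathbf B_{ii}=s_0,\quad \mathbf\Omega_{ii}=-\sum_{j\ne i}\mathbf\Omega_{ij}.
\]
If $\mathbf B$ is positive semidefinite and $\mathbf\Omega\mathbf B=0$, then the $s_{ij}$ are the squared distances of a central configuration of $n$ unit masses. It extends to a central configuration of any larger number of unit masses, with all new squared distances equal to $s_0$.
\end{lemma}
\begin{proof}
Take vectors $q_i$ with Gram matrix $\mathbf B/2$. Their squared distances are the $s_{ij}$. The vector $\sum_j\mathbf\Omega_{ij}q_j$ is orthogonal to all the $q_l$, so it vanishes. This is \eqref{eq:stress} with $\lambda=nw_0$. For the extension, use $\mathbf B\oplus s_0I$ and $\mathbf\Omega\oplus0$.
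\end{proof}

\subsection{Clifford and Hadamard matrices}\label{sec:2.2}

For $1\le j\le m$ let
\[
\Gamma_j=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(j-1)}\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes I_2^{\otimes(m-j)},
\]
and for a vector $Z$ with $m$ components put $\Gamma(Z)=\sum Z_j\Gamma_j$. These Jordan--Wigner matrices are symmetric and traceless, and
\[
\Gamma(Z)\Gamma(\tilde Z)+\Gamma(\tilde Z)\Gamma(Z)=2(Z\cdot\tilde Z)I.
\]
The $\Gamma_j$ have disjoint supports. Hence $W_m=\Gamma(1,\ldots,1)$ has entries $0,\pm1$ and satisfies $W_m^2=mI$.

A Hadamard matrix is a square matrix with entries $\pm1$ and orthogonal columns. The order of such a matrix can always be doubled. There is one of order $p+1$ for each prime $p\equiv3\pmod4$ \cite{Paley}. By Dirichlet's theorem, every positive integer therefore divides the order of some Hadamard matrix.

\section{The exclusion of continua for irrational exponents}\label{sec:3}

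Let $F$ be the field of germs of meromorphic functions at $0\in\C$, with derivation $f\mapsto\dot f$. Let $\Omega^1$ be the $F$-vector space of K\"ahler differentials of the abstract field extension $F/\C$. Define the $F$-linear map $\iota:\Omega^1\to F$ by $\iota(df)=\dot f$.

\begin{lemma}[Ax]\label{lem:ax}
\textup{(a)} Differentials $df_j/f_j$ that are linearly independent over $\Q$ are linearly independent over $\C$.

\textup{(b)} Let $\eta_j\in\ker\iota$ be $\C$-linear combinations of differentials of the form $df/f$. If they are linearly independent over $\C$, they are linearly independent over $F$.
\end{lemma}
\begin{proof}
By \cite{Ax} or \cite[Proposition~4]{Rosenlicht}, if $\sum c_l\,dg_l/g_l=0$ and the $c_l\in\C$ are linearly independent over $\Q$, then every $g_l$ is constant. Part (a) follows by writing the coefficients of a relation as integer combinations of $\Q$-independent numbers.

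For (b), use the Lie derivative $f\,dg\mapsto\dot f\,dg+f\,d\dot g$ on $\Omega^1$. It sends $df/f$ to $d(\dot f/f)$, so it sends $\eta_j$ to $d(\iota\eta_j)=0$. Apply it to a shortest $F$-linear relation among the $\eta_j$ in which one coefficient is $1$. The result is a shorter relation, so all the coefficients were constant.
\end{proof}

\begin{proposition}\label{prop:irr}
Let $\alpha>0$ be irrational and let the masses be positive. Along any germ of a holomorphic curve of normalized solutions that starts at a real central configuration, all $s_{ij}$ are constant.
\end{proposition}
\begin{proof}
Put $\sigma=\alpha/2$. For a pair $e=ij$ put $\mu_e=m_im_j$, $t_e=s_e^{-\sigma}$ and $P_e=\mu_et_e$. These are elements of $F$, and $P_e(0)>0$. Pairing \eqref{eq:stress} with $q_i$ and with $dq_i$, and summing over $i$, gives
\[
\sum_e\mu_et_e=\sum_e\mu_es_e,\qquad \sum_e P_e\frac{ds_e}{s_e}=\sum_e\mu_e\,ds_e .
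\]
Let $U$ be the common value in the first identity. Applying $\iota$ to the second gives $-\dot U/\sigma=\dot U$, so $U\in\C$. With $\xi_e=ds_e/s_e$ and $\zeta_e=dt_e/t_e$, we obtain
\begin{equation}\label{eq:tworel}
\sum_eP_e\xi_e=\sum_eP_e\zeta_e=0\quad\text{in }\Omega^1.
\end{equation}

Let $L$ be the $\Q$-span of all $\xi_e$ and $\zeta_e$, and let $R$ be the kernel of the natural map $F\otimes_\Q L\to\Omega^1$. Let $H\subset F\otimes_\Q L$ be the $F$-span of the elements $\eta_e=1\otimes\zeta_e+\sigma\otimes\xi_e$, and let $c$ be its codimension. The images of the $\eta_e$ lie in $\ker\iota$, so Lemma~\ref{lem:ax} gives $R\cap H=0$. We shall show that $\dim R\ge c$.

By \eqref{eq:tworel}, $\sum P_e\eta_e$ lies in $R\cap H$ and is therefore zero. Let $\nu:L\to\C$ be $\Q$-linear, and extend it $F$-linearly. Then $\sum\nu(\eta_e)P_e=0$ in $F$, with constant coefficients $\nu(\eta_e)$. Since $dP_e=P_e\zeta_e$, applying $d$ shows that
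\[
\rho(\nu):=\sum_e\nu(\eta_e)P_e\otimes\zeta_e\in R.
\]
As $\sigma$ is irrational, some automorphism of $\C$ takes it to a number $\sigma_1\ne\sigma$, and $\sigma_1\ne0$. The solutions $\nu$ of the system $\nu(\zeta_e)+\sigma\nu(\xi_e)=0$ form a complex space of dimension $c$. Hence so do the solutions of
\[
\nu(\zeta_e)+\sigma_1\nu(\xi_e)=0\quad\text{for all }e.
\]
Let $\nu_1,\ldots,\nu_c$ be a basis of the latter space. The vectors $(\nu_j(\xi_e))_e$ are linearly independent, and the complex conjugate functionals $\bar\nu_k$ satisfy
\[
\bar\nu_k(\rho(\nu_j))=-\bar\sigma_1(\sigma-\sigma_1)\sum_eP_e\,\nu_j(\xi_e)\overline{\nu_k(\xi_e)}.
\]
At $0$ this matrix is a nonzero multiple of a positive definite Hermitian matrix. Thus the $\rho(\nu_j)$ are independent over $F$, and $F\otimes_\Q L=R\oplus H$. Both summands are annihilated by $\iota$. Therefore $\dot s_e/s_e=\iota(\xi_e)=0$ for every $e$.
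\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)} and \textup{(ii)}]
Let $\alpha$ be irrational. If some $s_{ij}$ were nonconstant on the germ of the complex solution set at a real solution, it would be nonconstant on a holomorphic curve through that point. Proposition~\ref{prop:irr} excludes this. In particular, $(s_{ij})$ is constant on each connected component of the real solution set.

Fix $n$ and $D=n-1$. As $\alpha$ and the masses vary, the real solution sets form a family definable in the real exponential field, which is o-minimal \cite{Wilkie}. Their numbers of connected components are therefore bounded by some $C_n$ \cite[Chapter~3]{vdD}. This proves (i). It also shows that, for any $\alpha$, the number of classes is either infinite or at most $C_n$. The set $\mathcal E_n$ of exponents for which some positive masses have more than $C_n$ classes is definable, so it is a finite union of points and intervals. It contains no irrational number, and (ii) follows.
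\end{proof}

\section{The algebra generated by a rational force law}\label{sec:4}

From now on $\alpha$ is rational. Fix integers $0<a<b$ with $b/a=1+\alpha/2$, and an integer $d\ge3$.

Let $\T=\mathbb P^1(\R)^d$ and $\T_\C=\mathbb P^1(\C)^d$, with affine coordinates $y_1,\ldots,y_d$. The functions
\[
\theta_i=\frac{y_i}{1+y_i^2},\qquad \theta_{d+i}=\frac{y_i^2}{1+y_i^2},\qquad 1\le i\le d,
\]
embed $\T$ in $\R^{2d}$ as a product of circles. Let $\cA$ be the ring of quotients of polynomials in $\theta$ with rational coefficients, the denominator having no zero on $\T$. Let $\fm\subset\cA$ be the ideal of the point $y=0$. Then
\begin{equation}\label{eq:split}
\cA=\Q\oplus\Q\theta_1\oplus\cdots\oplus\Q\theta_d\oplus\fm^2.
\end{equation}
Let $\cG$ be the multiplicative group of those $g\in1+\fm$ that are positive on $\T$.

Points of $\T^2$ are written $(y,y')$. \emph{A prime denotes evaluation at $y'$, never a derivative.} Tensor products are over $\Q$, and $f\otimes g$ is identified with the function $fg'$. For $g\in\cG$ and $h\in\cA$ put
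\[
k_g=g^a(g')^{-b},\qquad \Delta h=h-h',\qquad \Lambda h=ah-bh'.
\]
Thus $k_{1+\epsilon h}=1+\epsilon\Lambda h+O(\epsilon^2)$, and
\begin{equation}\label{eq:square}
(\Lambda h)^2=(a-b)\Lambda(h^2)+ab\,(\Delta h)^2.
\end{equation}
Let $\cR$ be the real span of the $k_g$; it is a ring. Write $f_1\preceq f_2$ if $f_2-f_1$ is a finite combination of the $k_g$ with nonnegative coefficients. Let $\cO$ be the ring of quotients of real polynomials in $\theta,\theta'$ whose denominators have no zero on $\T^2$. Then $\cR$ lies in the subring
\[
\cQ=\{f\in\cO:\ b\,\partial_yf+a\,\partial_{y'}f=0\text{ on the diagonal }y=y'\}.
\]

By the extension theorem for places \cite[Chapter~5]{AM}, an $\R$-algebra homomorphism from a subalgebra of $\R(y,y')$ to $\C$ extends to a place of $\R(y,y')$ with values in $\C\cup\{\infty\}$. The values on the coordinates define a point of $\T_\C^2$, which we call a \emph{center} of the homomorphism. On functions regular at the center, the place is evaluation there.

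\subsection{Positivity with a denominator}

\begin{lemma}\label{lem:nonreal}
For each $z\in\T_\C^2\setminus\T^2$ there is $g\in\cG$ such that $k_g$ is regular at $z$,
\[
k_g(z)\notin\R,\qquad\text{and}\qquad |k_g(z)|>\max_{\T^2}k_g.
\]
There is a finite set $\cG_0\subset\cG$ such that, for each such $z$, some $k_g$ with $g\in\cG_0$ is regular and nonreal at $z$.
\end{lemma}
\begin{proof}
Choose $i$ such that the coordinates $y_i,y_i'$ of $z$ are not both in $\mathbb P^1(\R)$, and let $\zeta$ be the first nonreal one. For $p\in\Q(\sqrt{-1})$ near $\zeta$, $p\ne\zeta$, put
\[
h=\frac{y_i}{y_i-p}+\frac{y_i}{y_i-\bar p}\in\fm,\qquad \xi=\frac{\zeta}{\zeta-p}.
\]
As $p\to\zeta$, the function $h$ stays bounded on $\T$. Up to a bounded error, $\Lambda h(z)$ equals one of $a\xi$, $-b\xi$, $(a-b)\xi$, $a\xi-b\bar\xi$. Each of these is an invertible real-linear function of $\xi$, and $\xi$ can tend to infinity in any direction. So we can choose $p$ such that $\Lambda h(z)$ is nonreal and has real part larger than $\max_{\T^2}|\Lambda h|$. Take $g=1+\epsilon h$ with $\epsilon>0$ small and rational.

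Write such a $g$ as a quotient $G_1/G_2$ of binary forms of equal degree. The equation
\[
\operatorname{Im}\Bigl(G_1^a(G_2')^b\,\overline{G_2^a(G_1')^b}\Bigr)=0
\]
defines a real algebraic subset of the product of spheres $\T_\C^2$, outside which $k_g$ is regular and nonreal. The intersection of these subsets is $\T^2$. By the Noetherian property, finitely many of them have the same intersection.
\end{proof}

\begin{lemma}\label{lem:polya}
Let $g_1,\ldots,g_m\in\cG$ include $\cG_0$. Let $f$ be a real linear combination of the $k_j=k_{g_j}$ that is positive on $\T^2$. Then some positive multiple $u$ of a power of $\prod_j(1+k_j)$ satisfies $u\succeq1$ and $uf\succeq1$.
\end{lemma}
\begin{proof}
Put $\tau_j=k_j/(1+k_j)$, and let $Y\subset\C^m$ be the Zariski closure of the image of the rational map $\tau$ on $\T_\C^2$. The image is constructible, so each point of $Y$ is a limit of points $\tau(z_\nu)$. We may assume that $z_\nu\to z$. If $z\notin\T^2$, the limit has a nonreal coordinate by Lemma~\ref{lem:nonreal}. Hence $Y\cap\R^m=\tau(\T^2)$.

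We have $f\prod(1-\tau_j)=P(\tau)$ for a real polynomial $P$, which is positive on $Y\cap\R^m$. Add to $P$ a large multiple of the sum of the squares of real equations for $Y$. Then $P>0$ on $[0,1]^m$. Expand it as
\[
P=\sum_{0\le i_1,\ldots,i_m\le r}c_i\prod_j\tau_j^{i_j}(1-\tau_j)^{r-i_j}.
\]
These Bernstein coefficients satisfy $c_i=P(i/r)+O(1/r)$ uniformly in $i$, so they are all positive for large $r$. Multiplying by $\prod(1+k_j)^r$ gives
\[
f\prod_j(1+k_j)^{r-1}=\sum_ic_i\prod_jk_j^{i_j}\succeq c_0>0.\qedhere
\]
\end{proof}

\subsection{The structure along the diagonal}

\begin{lemma}\label{lem:local}
There is a finitely generated subgroup $\cG_1\supset\cG_0$ of $\cG$ with the following property. If $\cR_1$ is the real span of the $k_g$, $g\in\cG_1$, then every element of $\cQ$ is a quotient $f_1/f_2$ with $f_1,f_2\in\cR_1$ and $f_2>0$ on $\T^2$.
\end{lemma}
\begin{proof}
Choose $\cG_1$ so that, as $g$ ranges over $\cG_1$:
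\begin{enumerate}
\item the $k_g$ separate the points of $\T^2$;
\item their differentials span the cotangent space at each point off the diagonal;
\item at each point of $\T$, the $3$-jets of the $\log g$ span all $3$-jets modulo constants.
\end{enumerate}
At any given point or pair of points, these conditions are met by finitely many functions $1+\epsilon h$. Indeed, real polynomials in $\theta$ have arbitrary jets at finitely many points, and the signed measure with weights $a$ at $y$ and $-b$ at $y'$ determines $(y,y')$. Each condition fails on a real algebraic set, so finitely many generators suffice everywhere.

Let $\tilde\cR\subset\cQ$ be the ring of quotients in the statement. It is Noetherian. An ideal of $\tilde\cR$ or $\cO$ with no common zero on $\T^2$ contains a positive sum of squares, which is a unit. So the maximal ideals of both rings correspond to the points of $\T^2$.

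We claim that $\cO$ is integral over $\tilde\cR$. If $f\in\cO$ is not integral, then $1/f$ lies in a maximal ideal of $\tilde\cR[1/f]$. The residue field is a quotient of $\tilde\cR$, hence is $\R$. The residue map is thus real on the $k_g$ with $g\in\cG_0$, and its center lies in $\T^2$. But $f$ is regular there, so $1/f$ cannot map to zero. This proves the claim.

An element of a ring that is invertible in an integral extension is invertible in the ring. Hence $\cO=\tilde\cR[\theta,\theta']$, and $\cO$ and $\cQ$ are finite $\tilde\cR$-modules. It now suffices to show that $\tilde\cR$ and $\cQ$ have the same completion at each point of $\T^2$. By (1), both completions are subrings of the ring of formal power series at that point. Off the diagonal, both are the whole ring by (2).

At a diagonal point, use the same local coordinates on both factors, centered at the point, and substitute $y=\xi+b\tau$, $y'=\xi+a\tau$. Both completions lie in the complete local ring $\cQ^*$ of series with no terms of degree exactly one in $\tau$. If $\mathfrak n$ is its maximal ideal, a basis of $\mathfrak n/\mathfrak n^2$ is formed by the $\xi_i$ and the monomials in $\tau$ of degrees two and three. Let $\ell_j$ be the Taylor term of degree $j$ of $\log g$. Modulo constants and $\mathfrak n^2$,
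\[
\log k_g\equiv(a-b)\,\ell_1(\xi)+ab(b-a)\,\ell_2(\tau)+ab(b^2-a^2)\,\ell_3(\tau),
\]
and $k_g$ is congruent to a nonzero multiple of this. By (3), these classes span $\mathfrak n/\mathfrak n^2$. So the completion of $\tilde\cR$ is all of $\cQ^*$.
\end{proof}

\subsection{An order unit}

\begin{proposition}\label{prop:unit}
There is $e\in\cR$ with $e\succeq1$ and with the following properties.
\begin{enumerate}
\item[(a)] The formula $\|f\|=\inf\{c\ge0:-ce\preceq f\preceq ce\}$ defines a finite norm on $\cR$. The completion $\cB$ is a real commutative Banach algebra, up to an equivalent norm.
\item[(b)] The inclusion $\cR\to\cB$ extends to an algebra homomorphism $\cQ\to\cB$.
\item[(c)] Let $g_\epsilon$ be a quotient of two elements of $1+\epsilon\fm[\epsilon]$. The Taylor coefficients of $k_{g_\epsilon}$ in $\epsilon$ lie in $\cQ$, and the Taylor series converges to $k_{g_\epsilon}$ in $\cB$ for small rational $\epsilon$.
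\end{enumerate}
\end{proposition}
\begin{proof}
(a) Let $t$ be the sum of the $k_g$ over a finite symmetric generating set of $\cG_1$. Applying Lemma~\ref{lem:polya} to $c-t$, with $c$ large, gives $e\succeq1$ such that $te\preceq ce$. Each $g\in\cG_1$ then satisfies $k_g\preceq t^j\preceq t^je\preceq c^je$ for some $j$. So the norm is finite on $\cR_1$.

For any $g\in\cG$, write $k_g=f_1/f_2$ as in Lemma~\ref{lem:local}. Lemma~\ref{lem:polya} gives $u\in\cR_1$ with $uf_2\succeq1$. Then
\[
0\preceq k_g\preceq k_guf_2=uf_1\in\cR_1,
\]
so the norm is finite on $\cR$. It is definite because $|f|\le\|f\|e$ pointwise. If $-e\preceq f_1,f_2\preceq e$, then
\[
2(e^2\pm f_1f_2)=(e+f_1)(e\pm f_2)+(e-f_1)(e\mp f_2)\succeq0.
\]
Hence $\|f_1f_2\|\le\|e^2\|\,\|f_1\|\,\|f_2\|$ for all $f_1,f_2$.

(b) If $c>\max_{\T^2}k_g$, Lemma~\ref{lem:polya} gives $u\succeq1$ with $k_gu\preceq cu$, and so $0\preceq k_g^j\preceq c^ju$ for all $j$. Thus every character $\chi:\cB\to\C$ satisfies $|\chi(k_g)|\le\max_{\T^2}k_g$. By Lemma~\ref{lem:nonreal}, the center of $\chi|_\cR$ lies in $\T^2$, so $\chi|_\cR$ is evaluation at a point of $\T^2$. Consequently the elements of $\cR$ that are positive on $\T^2$ are invertible in $\cB$. Now apply Lemma~\ref{lem:local}.

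(c) Define $c\in\Q$ by $bc+a(1-c)=-ab$. For $g\in1+\epsilon\fm[\epsilon]$, put $G=cg+(1-c)g'$. Logarithmic differentiation on the diagonal shows that $g^aG$ and $(g')^bG$ lie in $1+\epsilon\cQ[\epsilon]$. So $k_{g_\epsilon}$ is a quotient of two elements of $1+\epsilon\cQ[\epsilon]$, and the Neumann series gives the assertion.
\end{proof}

\subsection{An identity in one variable}

Let $\mathcal D\subset\Q(t)$ be the ring of functions regular at $t=0$.

\begin{lemma}\label{lem:one}
There is a rational linear combination $E$ of functions $k_c=c(t)^ac(t')^{-b}$, with $c\in1+t\mathcal D$, such that
\[
E(t,t')=(t-t')^2\bigl(1+\rho(t,t')\bigr),\qquad \rho\in t^2\mathcal D\otimes t^2\mathcal D.
\]
\end{lemma}
\begin{proof}
The rational span $\mathcal K$ of the $k_c$ is a subring of $\mathcal D\otimes\mathcal D$, which is a localization of $\Q[t,t']$. Let $\pi_0,\pi_1,\pi_2$ be the reductions of $\mathcal D\otimes\mathcal D$ modulo $t-t'$, $(t')^2$ and $t^2$. Their targets $\mathcal D_0,\mathcal D_1,\mathcal D_2$ are local rings of dimension one.

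It suffices to find $E\in\mathcal K$ with the same three reductions as $(t-t')^2$. Indeed, both $\partial_tE+\partial_{t'}E$ and $b\,\partial_tE+a\,\partial_{t'}E$ then vanish on the diagonal, so $(t-t')^2$ divides $E$. Unique factorization gives the required form.

First, $\pi_i(\mathcal K)$ contains $t^2\mathcal D_i$ for $i=0,1$, and $(t')^2\mathcal D_2$ for $i=2$. To see this, note that for $m\ge1$ any $f$ is a rational combination of powers $(1+rf)^m$, $r\in\Q$. Taking $c=(1+rf)^{-1}$ with $f\in t^2\mathcal D$ settles $i=0$. Taking $c=1+rf$ shows that $t^2\mathcal D\subset\pi_1(\mathcal K)$, and multiplication by $\pi_1(k_{1+t})=(1+t)^a(1-bt')$ gives $t't^2\mathcal D$ as well. The case $i=2$ is symmetric.

Next, for $m\ne0$ let $F_m$ be the equation over $\Q$ of the irreducible plane curve parametrized by $((1+t)^m,(1-t)^m)$. These curves are distinct: in $\mathbb P^1\times\mathbb P^1$, the only finite nonzero second coordinate over a first coordinate $0$ or $\infty$ is $2^m$. With $(n_0,n_1,n_2)=(a-b,a,-b)$, put
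\[
e_i=\prod_{j\ne i}F_{n_j}(k_{1+t},k_{1-t})^2\in\mathcal K.
\]
Then $\pi_j(e_i)=0$ for $j\ne i$, while $\pi_i(e_i)$ is not nilpotent. Hence there is $m$ such that each $\pi_i(e_i\mathcal K)$ contains the $m$-th power of the maximal ideal of $\mathcal D_i$.

It is therefore enough to approximate $(t-t')^2$ by an element of $\mathcal K$ modulo $(t,t')^m$. For $f=t$ or $t^2$, let $c$ be a long Taylor polynomial of $\exp f$. Modulo $(t,t')^m$, the function $\Lambda f$ equals $\log k_c$, which equals a polynomial in $k_c$. Identity \eqref{eq:square} finishes the proof.
\end{proof}

\section{The choice of the distance functions}\label{sec:5}

We shall prescribe the sum $\sum n_g\,g^a\otimes g^{-b}$ exactly, with weights $n_g\ge0$, while bounding $\sum n_g\,g^a\otimes g^a$ and $\sum n_g\,g^{-b}\otimes g^{-b}$ from below.

\subsection{States}

Let $V=\cA/(\Q\oplus\Q\theta_1\oplus\cdots\oplus\Q\theta_d)$. By \eqref{eq:split}, $\fm^2$ maps isomorphically onto $V$. Write $[P]$ for the image in $\Sym^2V$ of a symmetric tensor $P\in\cA\otimes\cA$, and put $[f]^2=[f\otimes f]$. In the real vector space
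\[
\mathcal X=\cR\oplus(\R\otimes\Sym^2V)\oplus(\R\otimes\Sym^2V),
\]
let $\mathcal C$ be the convex cone generated by
\[
\bigl(k_g,[g^a]^2,[g^{-b}]^2\bigr),\qquad (0,-[f]^2,0),\qquad (0,0,-[f]^2)\qquad(g\in\cG,\ f\in\cA).
\]
For $f\in\fm$ and $m\ge1$, interpolation gives
\begin{equation}\label{eq:interp}
f=\sum_{j=0}^mc_j(1+r_jf)^m,
\end{equation}
where the $r_j$ are distinct small rational numbers and the $c_j\in\Q$ depend only on them. With $m=a$ and $m=b$, this shows that the $g^a$ span $\cA$, and so do the $g^{-b}$. By the Cauchy--Schwarz inequality and Proposition~\ref{prop:unit}(a), $(e,0,0)$ is an order unit: adding a large multiple of it to any element of $\mathcal X$ gives an element of $\mathcal C$.

A \emph{state} is a linear functional on $\mathcal X$ that is nonnegative on $\mathcal C$ and equals one at $(e,0,0)$. The states form a compact set for pointwise convergence. By the Hahn--Banach theorem, an element on which all states are strictly positive belongs to $\mathcal C$.

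Write a state as $(\phi,-\Theta,-\Theta^*)$. Then $\Theta$ and $\Theta^*$ are positive semidefinite symmetric bilinear forms on $\cA$ that factor through $V$. With $\Theta(f)=\Theta(f,f)$, we have
\begin{equation}\label{eq:state}
\phi(k_g)\ge\Theta(g^a)+\Theta^*(g^{-b})\qquad(g\in\cG).
\end{equation}
Since $|\phi(f)|\le\|f\|$, the functional $\phi$ extends to $\cB$, and hence to $\cQ$. Its value at a fixed element of $\cQ$ depends continuously on the state.

Call $f_\epsilon$ a \emph{regular family} if it is the quotient of an element of $\cA[\epsilon]$ by an element of $1+\epsilon\fm[\epsilon]$. Here and below $\epsilon$ is small and rational. For such a family,
\begin{equation}\label{eq:bounded}
\Theta(f_\epsilon)+\Theta^*(f_\epsilon)=O(1)\quad\text{as }\epsilon\to0,\text{ uniformly over all states}.
\end{equation}
Indeed, after subtracting constants we may assume $f_\epsilon\in\fm$. Each $1+r_jf_\epsilon$ is then a fixed element of $\cG$ times a family as in Proposition~\ref{prop:unit}(c). So $\|k_g\|$ is bounded for $g=(1+r_jf_\epsilon)^{\pm1}$, and \eqref{eq:bounded} follows from \eqref{eq:interp} and \eqref{eq:state}.

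For a state and $h\in\fm$, define
\[
\Psi(h)=\frac{ab}2\,\phi\bigl((\Delta h)^2\bigr)-a^2\Theta(h)-b^2\Theta^*(h).
\]

\begin{lemma}\label{lem:state}
If a state has $\phi(1)=0$, then $\Psi\ge0$ on $\fm$, and $\Psi$ is not identically zero.
\end{lemma}
\begin{proof}
Fix $h\in\fm$ and put $P_j=\Lambda(h^j)$. Apply \eqref{eq:state} to $g=\sum_{j\le4}(\epsilon h)^j/j!$. By Proposition~\ref{prop:unit}(c) and \eqref{eq:bounded},
\[
c_1\epsilon+c_2\epsilon^2+c_3\epsilon^3+c_4\epsilon^4+O(\epsilon^5)\ge0
\]
for small $\epsilon$ of either sign, where
\begin{align*}
c_1&=\phi(P_1),\\
2c_2&=\phi(P_1^2)-2a^2\Theta(h)-2b^2\Theta^*(h),\\
6c_3&=\phi(P_1^3)-6a^3\Theta(h,h^2)+6b^3\Theta^*(h,h^2),\\
24c_4&=\phi(P_1^4)-a^4\bigl(6\Theta(h^2)+8\Theta(h,h^3)\bigr)-b^4\bigl(6\Theta^*(h^2)+8\Theta^*(h,h^3)\bigr).
\end{align*}
Thus $c_1=0$ for every $h$, and \eqref{eq:square} gives $\Psi(h)=c_2\ge0$.

Suppose that $\Psi\equiv0$. Then $c_3=0$ and $c_4\ge0$ for every $h$. Polarizing the identities $c_2=0$ and $c_3=0$ gives
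\begin{align*}
\phi(P_iP_j)&=2a^2\Theta(h^i,h^j)+2b^2\Theta^*(h^i,h^j),\\
\phi(P_1^2P_2)&=2a^3\bigl(\Theta(h^2)+2\Theta(h,h^3)\bigr)-2b^3\bigl(\Theta^*(h^2)+2\Theta^*(h,h^3)\bigr).
\end{align*}
Expansion in $h$ and $h'$ verifies the identity
\begin{equation}\label{eq:quartic}
P_1^4=2(a-b)P_1^2P_2-(a-b)^2P_2^2-ab\bigl((a-b)P_4-4P_1P_3+3P_2^2\bigr).
\end{equation}
Substitute these formulas and $\phi(P_4)=0$ into $c_4$. The terms involving $h^3$ cancel, and there remains
\[
12c_4=-(a+b)\bigl(a^2(2a+b)\,\Theta(h^2)+b^2(a+2b)\,\Theta^*(h^2)\bigr).
\]
Since $c_4\ge0$, we get $\Theta(h^2)=\Theta^*(h^2)=0$. The squares $h^2$ span $\fm^2$ and the forms are semidefinite, so $\Theta=\Theta^*=0$.

Now $\phi$ vanishes on $1$ and, by polarization, on all products of at most three factors $\Lambda h$. By the polarized form of \eqref{eq:quartic}, these products span the unital $\Q$-algebra $\mathcal L$ generated by the $\Lambda h$, $h\in\cA$. We show that $\mathcal L$ contains every $k_g$. This contradicts $\phi(e)=1$.

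By \eqref{eq:square}, $\mathcal L$ contains all products $\Delta h_1\Delta h_2$. Let $\mathcal I$ be the ideal of $\mathcal L$ that they generate. For $f\in\cA$ it is stable under multiplication by $af-bf'$. It is also stable under multiplication by $f+f'$, because
\[
(f+f')\Delta h_1\Delta h_2=\Delta(fh_1)\Delta h_2+\Delta h_1\Delta(fh_2)-\Delta f\,\Delta(h_1h_2).
\]
So $\mathcal I$ is an ideal of $\cA\otimes\cA$. Finally, $k_g-\Lambda(g^{a-b})/(a-b)$ is a Laurent polynomial in $g,g'$ divisible by $(g-g')^2$. It lies in $\mathcal I$, and therefore $k_g\in\mathcal L$.
\end{proof}

\subsection{Second moments}

Let $\sigma_1,\ldots,\sigma_\ell$ be the sums $\theta_i+\theta_j$, $1\le i\le j\le2d$. Define unit vectors with components in $\cA$ by
\[
J_i=\Bigl(\frac{1-\sigma_i^2}{1+\sigma_i^2},\frac{2\sigma_i}{1+\sigma_i^2}\Bigr),\qquad\text{so that}\qquad
J_i\cdot J_i'-1=\frac{-2(\Delta\sigma_i)^2}{(1+\sigma_i^2)(1+(\sigma_i')^2)}.
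\]
Every $\Delta h$ lies in the ideal of $\cA\otimes\cA$ generated by the $\Delta\theta_j$. Hence every $(\Delta h)^2$ lies in the ideal generated by the $J_i\cdot J_i'-1$.

\begin{proposition}\label{prop:moments}
There is a finite list $h^0$ in $\fm$, containing $\theta_1,\ldots,\theta_d$, with the following property. For every finite list $h=(h_j)$ in $\fm$ extending $h^0$, there are a rational $T>0$, a power of two $N\ge2$, and $g_1,\ldots,g_N\in\cG$ such that the functions
\begin{equation}\label{eq:xl}
\eta=\frac{ab}2\sum_jh_j^2,\qquad \bar s=1+\frac\eta T,\qquad
x_l=\frac{\bar s-g_l^a}{a},\qquad x_l^*=\frac{g_l^{-b}-\bar s}{b}
\end{equation}
satisfy $\sum_lx_l=\sum_lx_l^*=0$ and
\begin{align}
\frac TN\sum_lx_l\otimes x_l^*&=L+\sum_{i,\nu}(J_i\cdot J_i'-1)\,u_{i\nu}\otimes u_{i\nu}^*,\label{eq:m1}\\
\frac TN\sum_lx_l\otimes x_l&=L+\sum_{i,\nu}(J_i\cdot J_i'+1)\,u_{i\nu}\otimes u_{i\nu}+\sum_\nu v_\nu\otimes v_\nu,\label{eq:m2}\\
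\frac TN\sum_lx_l^*\otimes x_l^*&=L+\sum_{i,\nu}(J_i\cdot J_i'+1)\,u_{i\nu}^*\otimes u_{i\nu}^*+\sum_\nu v_\nu^*\otimes v_\nu^*.\label{eq:m3}
\end{align}
Here the sums are finite, $u_{i\nu},u_{i\nu}^*,v_\nu,v_\nu^*\in\fm^2$, and
\[
L=\sum_jh_j\otimes h_j+\frac{\eta\otimes\eta}{abT}.
\]
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:state} and compactness, we can choose $h^0$ so that $\sum_j\Psi(h_j^0)>0$ for every state with $\phi(1)=0$. The same then holds for $h$. Every state has $\phi(1)\ge0$. By compactness again, for a large rational $T$ all states satisfy
\begin{equation}\label{eq:strict}
T\phi(1)+\sum_j\Psi(h_j)-\frac{1+b/a}{T}\bigl(\Theta(\eta)+\Theta^*(\eta)\bigr)\ge c
\end{equation}
with a fixed $c>0$.

With $E$ from Lemma~\ref{lem:one}, put
\[
K_\epsilon=T+\frac{ab}{2\epsilon^2}\sum_jE(\epsilon h_j,\epsilon h_j').
\]
For small $\epsilon\ne0$ this belongs to $\cR$. By Proposition~\ref{prop:unit}(c) it tends in $\cB$ to $T+\frac{ab}2\sum(\Delta h_j)^2$. Expressing each $(\Delta h_j)^2$ through the $J_i\cdot J_i'-1$, we can write
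\begin{equation}\label{eq:Keps}
K_\epsilon=T+\frac{ab}2\sum_j(\Delta h_j)^2-ab\sum_{i,\nu}(J_i\cdot J_i'-1)\,u_{i\nu}\otimes u_{i\nu}^*.
\end{equation}
The number of terms is independent of $\epsilon$. Each $u_{i\nu}$ and $u^*_{i\nu}$ lies in $\fm^2$ and is $\epsilon^2$ times a regular family.

Let $U$ and $U^*$ be the sums over $i,\nu$ in \eqref{eq:m2} and \eqref{eq:m3}. By \eqref{eq:bounded} and \eqref{eq:strict}, for small $\epsilon$ every state is positive on $(K_\epsilon,[Y],[Y^*])$, where
\begin{align*}
Y&=a^2\Bigl(\sum_jh_j\otimes h_j+U\Bigr)+\frac{1+b/a}T\,\eta\otimes\eta,\\
Y^*&=b^2\Bigl(\sum_jh_j\otimes h_j+U^*\Bigr)+\frac{1+b/a}T\,\eta\otimes\eta.
\end{align*}
Fix such an $\epsilon$. The triple lies in $\mathcal C$, so there are finitely many weights $n_g\ge0$ with
\begin{equation}\label{eq:weights}
\sum n_gk_g=K_\epsilon,\qquad \sum n_g[g^a]^2\ge[Y],\qquad \sum n_g[g^{-b}]^2\ge[Y^*],
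\end{equation}
where the inequalities mean that the differences are positive semidefinite. The triple and the generators of $\mathcal C$ are defined over $\Q$, so the $n_g$ may be taken rational. Setting $y$, $y'$ or both equal to $0$ in \eqref{eq:Keps} gives
\[
\sum n_g=T,\qquad \sum n_gg^a=\sum n_gg^{-b}=T+\eta.
\]

Increasing $T$ and the weight of $g=1$ by the same amount preserves these identities and \eqref{eq:weights}. We may therefore assume that $T=N/r$, where $r$ is a common denominator of the weights and $N\ge2$ is a power of two. List each $g$ exactly $rn_g$ times. Then $\sum x_l=\sum x_l^*=0$. The left side of \eqref{eq:m1} equals $(T\bar s\otimes\bar s-K_\epsilon)/(ab)$, so \eqref{eq:m1} follows from \eqref{eq:Keps}.

Consider the symmetric tensor $P=\frac TN\sum x_l\otimes x_l-L-U\in\fm\otimes\fm$. Modulo $\fm^2$ we have $x_l\equiv1-g_l\equiv x_l^*$. Thus \eqref{eq:m1} gives $P\in\fm\otimes\fm^2$, and by symmetry $P\in\fm^2\otimes\fm^2$. Moreover,
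\[
a^2[P]=\sum n_g[g^a]^2-\frac{1+a/b}{T}[\eta]^2-a^2\sum_j[h_j]^2-a^2[U]\ge0
\]
by \eqref{eq:weights}. Since $\fm^2\cong V$, the tensor $P$ is positive semidefinite. Positive rational numbers are sums of rational squares, so $P=\sum v_\nu\otimes v_\nu$ with $v_\nu\in\fm^2$. This is \eqref{eq:m2}. The proof of \eqref{eq:m3} is the same, with $1+b/a$ in place of $1+a/b$.
\end{proof}

\section{A matrix solution with the same second moments}\label{sec:6}

The \emph{second moment} of a finite list of vectors $z_l$ is $\sum z_l\otimes z_l$. The second moment of a matrix with vector entries is that of the list of all its entries. In matrix formulas, a scalar stands for the corresponding multiple of the identity.

\begin{proposition}\label{prop:matrix}
For a suitable list $h$, the functions in Proposition~\ref{prop:moments} have the following property. There are traceless symmetric matrices $X,X^*$ over $\cA$, a number $0<\vartheta\le a/(2b)$, and for each small $\delta>0$ a $(d-2)$-sphere $\Sigma_\delta\subset\T$, such that:
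\begin{enumerate}
\item[(a)] The second moment of the matrix $\mathbf X=(X,X^*)$, with entries in $\cA\oplus\cA$, is a positive multiple of that of the list $(x_l,x_l^*)$.
\item[(b)] On $\Sigma_\delta$ we have $(X^*-\vartheta\delta)(X+\delta)=0$, and the spectrum of $X$ lies in $[-\delta,2\vartheta\delta]$.
\item[(c)] On $\Sigma_\delta$ the function $\bar s$ is a constant larger than one. This constant is continuous in $\delta$ and tends to one as $\delta\to0$.
\item[(d)] The map $(x_1,\ldots,x_N)$ is injective on $\Sigma_\delta$, and $\sum_lx_l^2\ge2N(\bar s-1)/(ab)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Use $\theta_1,\ldots,\theta_d$ as coordinates near $0$. Fix a rational $c>|\partial_1h^0(0)|$ and put $\beta=c\,\theta_1$. Choose an integer $\tau>1$ so large that
\[
\mu=\frac{\tau-1}{\tau+\ell+2},\qquad \vartheta=\frac{1-\mu}{1+\mu}
\]
satisfy $\vartheta\le a/(2b)$, and put $\omega=\tau+1-(\tau-1)\mu>0$. Let $h$ consist of $h^0$, the components of all $\beta J_i$, and rational multiples of $\beta$ whose squares add up to $\omega\beta^2$. Apply Proposition~\ref{prop:moments}. Let $Z$ consist of $h^0$ and rational multiples of $\eta$ whose squares add up to $\eta^2/(abT)$. Then
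\begin{equation}\label{eq:L}
L=Z\cdot Z'+\beta\beta'\Bigl(\sum_iJ_i\cdot J_i'+\omega\Bigr).
\end{equation}

For any list $z_1,\ldots,z_m$, there is a random vector $z$ of mean zero such that the expectation of $z\otimes z$ is $\sum z_\nu\otimes z_\nu$. It takes each value $\pm mz_\nu$ with probability $1/(2m^2)$ and is zero otherwise. Form in this way $(u_i,u_i^*)$ from the list $(u_{i\nu},u_{i\nu}^*)_\nu$, and $v,v^*$ from the lists $(v_\nu),(v_\nu^*)$. Consider the following pairs of blocks.
\[
\begin{array}{c|c|c}
\text{weight}&B&\Omega\\\hline
1&\Gamma(Z)+\beta&\Gamma(Z)-\beta\\
1\text{ for each }i\le\ell&(\beta+u_i)(\Gamma(J_i)+1)&(\beta+u_i^*)(\Gamma(J_i)-1)\\
\tau&2\beta+v&0\\
1&0&-2\beta+v^*
\end{array}
\]
Let $B$ and $\Omega$ be block diagonal matrices that contain these blocks for all values of the random vectors. Choose the multiplicities so that the total dimension occupied by each block is proportional to its weight times its probability. Let $\Tr$ be the multiple of the trace with $\Tr I=\tau+\ell+2$. Then
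\[
X=B-(1+\mu)\beta,\qquad X^*=\Omega+(1-\mu)\beta
\]
are traceless.

With the random vectors replaced by zero, $X$ and $X^*$ become the same matrix $X_0$. Its blocks are $\Gamma(Z)$, $\beta\Gamma(J_i)$, $\beta$ and $-\beta$, each diminished by $\mu\beta$. By \eqref{eq:L}, $\Tr(X_0X_0')=L$. Since the random vectors have mean zero, $\Tr(X(X^*)')$, $\Tr(XX')$ and $\Tr(X^*(X^*)')$ are the right sides of \eqref{eq:m1}, \eqref{eq:m2} and \eqref{eq:m3}. This proves (a).

Define $\Sigma_\delta$ near $0$ by
\[
(1+\mu)\beta=\delta,\qquad |Z|^2=\beta^2.
\]
Put $(\theta_2,\ldots,\theta_d)=\theta_1\xi$. The function $|Z|^2/\theta_1^2$ extends smoothly to $\theta_1=0$, with value $|dh^0(0)(1,\xi)|^2$. Since $dh^0(0)$ is injective and $c>|\partial_1h^0(0)|$, the level $c^2$ of this function is a nondegenerate ellipsoid. The implicit function theorem gives a sphere $\Sigma_\delta$ at distance $O(\delta)$ from $0$.

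On $\Sigma_\delta$ we have $\Gamma(Z)^2=\beta^2$ and $\Gamma(J_i)^2=1$, so $\Omega B=0$. Elements of $\fm^2$ are $O(\delta^2)$ there, so the spectrum of $B$ lies in $[0,2\beta+O(\delta^2)]$. Since $(1-\mu)\beta=\vartheta\delta$, this proves (b). Also, on $\Sigma_\delta$,
\[
\frac{2\eta}{ab}+\frac{\eta^2}{abT}=L(y,y)=(1+\ell+\omega)\beta^2,
\]
which gives (c), because $\eta\ge0$.

Finally, the quantity $\frac TN\sum(\Delta x_l)^2=\Tr\bigl((X-X')^2\bigr)$ is at least $|Z-Z'|^2$, and $Z$ contains the coordinates $\theta_1,\ldots,\theta_d$. This gives injectivity. The inequality in (d) follows from \eqref{eq:m2} at $y=y'$, since $L(y,y)\ge2\eta/(ab)$.
\end{proof}

\section{Symmetric matrices with prescribed entries}\label{sec:7}

Let $\cJ$ be a vector space over $\Q$, and let $A$ be a symmetric matrix with entries in $\cJ$. A matrix over $\cJ$ is \emph{derived from $A$ with factor $\kappa>0$} if it equals $\kappa\,O(A\otimes I_m)O^T$ for some $m$ and some real orthogonal matrix $O$. The equality is taken in $\R\otimes\cJ$. This relation is transitive, and it preserves second moments up to a positive factor.

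\subsection{Entries prescribed up to sign}

\begin{proposition}\label{prop:signed}
Let $A\ne0$ be symmetric and traceless. Suppose that its second moment is a positive multiple of that of a list $z_1,\ldots,z_N\in\cJ$. Then some matrix derived from $A$ has zero diagonal and all its entries in $\{0,\pm z_1,\ldots,\pm z_N\}$.
\end{proposition}
\begin{proof}
The entries of $A$ and the $z_l$ have the same span, and we may take this span to be $\cJ$. Consider formal rational combinations of symbols $\ang x$, $x\in\cJ$, with $\ang{-x}=\ang x$ and $\ang0=0$. The \emph{profile} of a symmetric matrix $G$ with zero diagonal is $\sum_{i<j}\ang{G_{ij}}$. Call a combination \emph{attainable} if it is a positive multiple of the profile of such a matrix derived from $A$. We must show that $\sum\ang{z_l}$ is attainable.

By a \emph{stack} of a matrix $G$ we mean a list $(G^\iota)_{\iota\in\mathcal I}$ of conjugates of $G$ by permutation matrices, in which every permutation is used equally often and $|\mathcal I|$ is the order of a Hadamard matrix. By Section~\ref{sec:2.2}, $|\mathcal I|$ can be made divisible by any given integer.

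\emph{Step 1: some combination is attainable.} Take the direct sum of a stack of $A$. Its rows are indexed by pairs $(i,\iota)$. For each $i$, change the basis on $\{i\}\times\mathcal I$ by a normalized Hadamard matrix. The entries stay in $\cJ$. Each new diagonal entry is the average of the $A^\iota_{ii}$ over $\iota$, which is zero because $A$ is traceless.

\emph{Step 2: scaling.} In an attainable combination, any portion $c\ang x$ may be replaced by $cr^{-2}\ang{rx}$, where $c$ and $r$ are positive rational numbers.

Let $G$ have zero diagonal, and assign a positive integer $r_e$ to each pair $e=\{i,j\}$ of its indices. For singletons put $r_{\{i\}}=\prod_{e\not\ni i}r_e$, and let $R=\prod_er_e$. Define
\[
O_i=\bigotimes_SO_{i,S},\qquad
O_{i,S}=\begin{cases}W_{r_S}/\sqrt{r_S},&i\in S,\\ I,&i\notin S,\end{cases}
\]
where $S$ runs over all singletons and pairs. For $i\ne j$, the product of the $r_S$ over the sets $S$ containing exactly one of $i,j$ is $(R/r_{ij})^2$. Hence the orthogonal matrix $O_iO_j^T$ has entries $0,\pm r_{ij}/R$, with $(R/r_{ij})^2$ nonzero entries in each row. The block matrix $(R\,G_{ij}O_iO_j^T)$ is derived from $G$. Its profile is proportional to $\sum_{i<j}r_{ij}^{-2}\ang{r_{ij}G_{ij}}$.

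To obtain the stated move, first take enough copies of $G$ for the portion to consist of whole entries. Write $r=r_1/r_2$, assign $r_1$ to those entries and $r_2$ to all other pairs, and divide the result by $r_2$.

\emph{Step 3: mixing.} Let $x,z$ be linearly independent. In an attainable combination, any rational portion $c(\ang x+\ang z)$ may be replaced by $\frac c2(\ang{x+z}+\ang{x-z})$.

Take a stack of $G$ with $|\mathcal I|$ sufficiently divisible. For $i\ne j$, the sum $\sum_\iota\ang{G^\iota_{ij}}$ is a multiple of the profile of $G$ and does not depend on $i,j$. For each pair $\{i,j\}$, choose disjoint pairs $\{\iota_1,\iota_2\}\subset\mathcal I$ with $G_{ij}^{\iota_1}=\pm x$ and $G_{ij}^{\iota_2}=\pm z$, in the number that makes up the given portion. Call them \emph{links} with label $\{i,j\}$. For each $i$, also choose a spanning tree on $\mathcal I$, and call its edges links with label $\{i\}$. Links with different labels are regarded as different.

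Let $\mathcal Z$ be the $\F_2$-vector space with the links as a basis, and let $\partial:\mathcal Z\to\F_2^{\mathcal I}$ be the boundary map. Say that $(\iota_1,\gamma_1)$ and $(\iota_2,\gamma_2)$ in $\mathcal I\times\mathcal Z$ belong to the same \emph{$i$-class} if $\gamma_1+\gamma_2$ is supported on links whose labels contain $i$ and
\[
\partial(\gamma_1+\gamma_2)=\iota_1+\iota_2.
\]
The links whose labels contain $i$ form a connected graph, and their number is independent of $i$. So all classes have the same size $|\mathcal I|2^m$, where $m$ is the cycle rank of that graph. This size is the order of a Hadamard matrix.

If two distinct elements share both an $i$-class and a $j$-class, then $\gamma_1+\gamma_2$ is supported on the links labeled $\{i,j\}$. These are disjoint, so $\gamma_1+\gamma_2$ is a single link $\{\iota_1,\iota_2\}$. Thus the $i$-class and the $j$-class of $(\iota,\gamma)$ meet in two elements if $\iota$ lies on a link labeled $\{i,j\}$, and in one element otherwise.

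Form the direct sum of the $G^\iota$ over all $(\iota,\gamma)\in\mathcal I\times\mathcal Z$. For each $i$ and each $i$-class $K$, change the basis on $\{i\}\times K$ by a normalized Hadamard matrix. Multiply the result by the common size of the classes. The blocks between two $i$-classes vanish. The block between an $i$-class $K_1$ and a $j$-class $K_2$ is
\[
\sum_{p=(\iota,\gamma)\in K_1\cap K_2}G^\iota_{ij}\,H_{1,p}H_{2,p}^T,
\]
where $H_{1,p}$ and $H_{2,p}$ are columns of the two Hadamard matrices. If the intersection has one element, all entries of the block are $\pm G^\iota_{ij}$. If it has two, orthogonality of the columns shows that half of the entries are $\pm(x+z)$ and half are $\pm(x-z)$. This is the stated move.

\emph{Step 4: the moves suffice.} For nonnegative combinations, write $\fp\sim\fp_1$ if they are joined by moves from Steps 2 and 3. A scaling is undone by a scaling. A mixing is undone by a second mixing followed by scalings. So $\sim$ is an equivalence relation, and it is compatible with sums and with positive rational multiples.

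Let $\fp$ be attainable, and let $\fp_1$ be the multiple of $\sum\ang{z_l}$ with the same image under $\ang x\mapsto x\otimes x$. Let $\mathcal N$ be the span of the differences produced by the moves. Modulo $\mathcal N$, the map $x\mapsto\ang x$ satisfies the parallelogram law. It is therefore a quadratic map over $\Q$ and factors linearly through $x\otimes x$. Hence $\fp_1-\fp\in\mathcal N$. Fix an expression of it as a finite combination of such differences.

The support of $\fp$ spans $\cJ$. By applying moves to small portions, we find $\fp_2\sim\fp$ whose support contains every symbol in that expression. Along the segment from $\fp+\fp_2$ to $\fp_1+\fp_2$, the coefficients of these symbols are bounded away from zero. So we can traverse the segment by repeating the moves many times with small coefficients. This gives
\[
2\fp\sim\fp+\fp_2\sim\fp_1+\fp_2\sim\fp_1+\fp.
\]
Exchanging $\fp$ and $\fp_1$ gives $2\fp_1\sim\fp_1+\fp$. Hence $\fp_1\sim\fp$, and $\fp_1$ is attainable.
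\end{proof}

\subsection{Removal of the signs}\label{sec:7.2}

Let $N\ge2$ be a power of two. On a finite field of characteristic two, let $\psi(x)$ be $-1$ raised to the absolute trace of $x$. Given $z_1,\ldots,z_N\in\cJ$ and a bijection $\pi:\F_N\to\{1,\ldots,N\}$, put
\[
\hat\pi(\chi)=\sum_{\gamma\in\F_N}\psi(\chi\gamma)\,z_{\pi(\gamma)},\qquad \chi\in\F_N^\times.
\]

\begin{proposition}\label{prop:unsigned}
In the situation of Proposition~\ref{prop:signed}, suppose also that $N$ is a power of two and $\sum z_l=0$. For arbitrarily large $\kappa$, there is a finite simple graph with a bijection $\pi_{ij}=\pi_{ji}$ on each edge, such that the following holds. For every $\chi\in\F_N^\times$, the matrix with entries $\hat\pi_{ij}(\chi)$ on the edges, and zero elsewhere, is derived from $A$ with factor $\kappa$.
\end{proposition}
\begin{proof}
Regard $\hat\pi$ as a vector in $\cJ^{N-1}$, and let $S=\sum z_l\otimes z_l$. The average over $\pi$ of $z_{\pi(\gamma_1)}\otimes z_{\pi(\gamma_2)}$ is $S/N$ if $\gamma_1=\gamma_2$, and $-S/(N(N-1))$ otherwise. So the average of $\hat\pi(\chi_1)\otimes\hat\pi(\chi_2)$ is $NS/(N-1)$ if $\chi_1=\chi_2$, and zero otherwise.

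Let $A_\chi=I\otimes\cdots\otimes A\otimes\cdots\otimes I$, with $N-1$ factors and $A$ in position $\chi$. Since $A$ is traceless, the second moment of the matrix $(A_\chi)_\chi$ over $\cJ^{N-1}$ is proportional to that of the list of all $\hat\pi$. Proposition~\ref{prop:signed} gives a matrix $G$ over $\cJ^{N-1}$ with zero diagonal, whose nonzero entries have the form $\varepsilon_{ij}\hat\pi_{ij}$ with $\varepsilon_{ij}=\pm1$. All its components $G(\chi)$ are derived from $A$ with the same factor. Put $\varepsilon_{ij}=1$ for the remaining pairs.

Let $\F\supset\F_N$ be a finite field with $Q$ elements, large enough to contain distinct elements $t_i$ indexed by the rows of $G$. For $\chi,t\ne0$ and $p,r,u,v\in\F$,
\begin{equation}\label{eq:gauss}
\sum_{\xi,\zeta\in\F}\psi\bigl(\chi(t\xi\zeta+p\xi^2+r\zeta^2+u\xi+v\zeta)\bigr)
=Q\,\psi\Bigl(\frac{pr}{t^2}\Bigr)\psi\Bigl(\chi\,\frac{tuv+pv^2+ru^2}{t^2}\Bigr).
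\end{equation}
To check this, shift $\xi$ by $v/t$ and $\zeta$ by $u/t$, and then sum over $\xi$ using $\psi(x^2)=\psi(x)$.

Fix a pair $e=\{i_0,j_0\}$. Put $p_{i_0}=1$, choose $r_{j_0}$ with $\psi(r_{j_0}/(t_{i_0}+t_{j_0})^2)=\varepsilon_e$, and let all other $p_i$ and $r_i$ be zero. Define orthogonal matrices of order $Q^2$ by
\[
(O_{i,e}^\chi)_{(u,v),(\xi,\zeta)}=Q^{-1}\psi\bigl(\chi(t_i\xi\zeta+p_i\xi^2+r_i\zeta^2+u\xi+v\zeta)\bigr).
\]
Let $i\ne j$. By \eqref{eq:gauss} and transitivity of the trace, each entry of $Q\,O_{i,e}^\chi(O_{j,e}^\chi)^T$ has the form $\varepsilon\,\psi(\chi\gamma)$, where $\gamma\in\F_N$ is independent of $\chi$ and $\psi$ is now the character of $\F_N$. The sign is $\varepsilon=\varepsilon_e$ if $\{i,j\}=e$, and $\varepsilon=1$ otherwise.

Put $O_i^\chi=\bigotimes_eO_{i,e}^\chi$, and let $m$ be the number of pairs. The block matrix
\[
\bigl(Q^m\,G_{ij}(\chi)\,O_i^\chi(O_j^\chi)^T\bigr)_{i,j}
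\]
is derived from $G(\chi)$ with factor $Q^m$. Each of its entries, as a function of $\chi$, is zero or has the form $\psi(\chi\gamma)\hat\pi_{ij}(\chi)$. The latter is the transform of the bijection $\pi_{ij}(\,\cdot+\gamma)$. Since $Q$ can be arbitrarily large, so can $\kappa$.
\end{proof}

\section{Completion of the construction}\label{sec:8}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(iii)}]
Take $d=k+2$ and the data of Proposition~\ref{prop:matrix}. For small $\delta>0$, let $\bar s>1$ be the constant value on $\Sigma_\delta$, and put
\[
w_0=\bar s,\qquad s_0=\bar s^{-a/b}.
\]
Let $s_1$ be the unique positive solution of
\begin{equation}\label{eq:s1}
N(w_1-w_0)=\frac ba\,\vartheta s_1,\qquad w_1=s_1^{-b/a}.
\end{equation}
Then $0<s_1<s_0<1$. Moreover, $s_1$ is continuous in $\delta$ and has a positive limit as $\delta\to0$.

Apply Proposition~\ref{prop:unsigned} to $A=\mathbf X$ and $z_l=(x_l,x_l^*)$. If $\kappa$ is large enough, the intermediate value theorem gives an admissible $\delta$ with
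\begin{equation}\label{eq:kappa}
s_1=a\kappa\delta.
\end{equation}
Fix $\kappa$, the graph and $\delta$. The bodies are the pairs $(i,\gamma)$, where $i$ is a vertex of the graph and $\gamma\in\F_N$. For $y\in\Sigma_\delta$, define the squared distance between distinct bodies $(i,\gamma_1)$ and $(j,\gamma_2)$ to be
\[
\begin{cases}
s_1,&i=j,\\
g_l(y)^a\ \text{ with }l=\pi_{ij}(\gamma_1+\gamma_2),&ij\text{ is an edge},\\
s_0,&\text{otherwise}.
\end{cases}
\]

We verify the hypotheses of Lemma~\ref{lem:gram}. By \eqref{eq:xl}, the entries of $\mathbf B$ and $\mathbf\Omega$ over an edge are $s_0-\bar s+ax_l$ and $bx_l^*$. Since $\sum x_l^*=0$, every diagonal entry of $\mathbf\Omega$ equals $-(N-1)(w_1-w_0)$. For each $\chi\in\F_N$, both matrices preserve the space of vectors of the form $f(i)\psi(\chi\gamma)$. These spaces give an orthogonal decomposition.

Let $\chi\ne0$. By Proposition~\ref{prop:unsigned}, \eqref{eq:s1} and \eqref{eq:kappa}, a single orthogonal change of basis turns the restrictions of $\mathbf B$ and $\mathbf\Omega$ into direct sums of copies of
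\[
s_1+a\kappa X=a\kappa(X+\delta),\qquad -N(w_1-w_0)+b\kappa X^*=b\kappa(X^*-\vartheta\delta).
\]
Proposition~\ref{prop:matrix}(b) gives $\mathbf B\ge0$ and $\mathbf\Omega\mathbf B=0$ on this space.

For $\chi=0$ the restriction of $\mathbf\Omega$ is zero. If $\mathbf A$ is the adjacency matrix of the graph, the restriction of $\mathbf B$ is
\begin{equation}\label{eq:trivial}
\bigl(s_1+N(s_0-s_1)\bigr)I-N(\bar s-s_0)\mathbf A.
\end{equation}
To show that this is positive, we bound the degrees of the graph. For $\chi\ne0$, let $X_\chi$ be the first component of the matrix in Proposition~\ref{prop:unsigned}, evaluated at $y$. It has zero diagonal, and $(X_\chi+\kappa\delta)(2\vartheta\kappa\delta-X_\chi)\ge0$. Hence
\[
(X_\chi^2)_{ii}\le2\vartheta\kappa^2\delta^2=2\vartheta s_1^2/a^2.
\]
By Parseval's identity and Proposition~\ref{prop:matrix}(d),
\[
\deg(i)\,\frac{2N^2(\bar s-1)}{ab}\le\deg(i)\,N\sum_lx_l^2=\sum_{\chi\ne0}(X_\chi^2)_{ii}\le\frac{2N\vartheta s_1^2}{a^2}.
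\]
Since $0<\bar s-s_0\le2(\bar s-1)$ and $\vartheta\le a/(2b)$, it follows that
\[
N(\bar s-s_0)\deg(i)\le s_1^2<s_1.
\]
Thus \eqref{eq:trivial} is diagonally dominant and positive definite.

Lemma~\ref{lem:gram} now gives a central configuration of unit masses for each $y\in\Sigma_\delta$. It also extends these configurations to every larger number $n$ of unit masses, and each extension spans at most $n-1$ dimensions. The distances depend continuously on $y$.

The squared distance $s_1$ does not depend on $y$, so two similar members of the family have the same distances. The graph has an edge because $\mathbf X\ne0$, so every $g_l(y)^a$ occurs as a squared distance. By Proposition~\ref{prop:matrix}(c) and (d), these numbers determine $y$. Distinct points of the $k$-sphere $\Sigma_\delta$ therefore give nonsimilar central configurations.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} A.~Albouy and A.~Chenciner, \emph{Le probl\`eme des $n$ corps et les distances mutuelles}, Invent. Math. 131 (1998), 151--184.
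\bibitem{AK} A.~Albouy and V.~Kaloshin, \emph{Finiteness of central configurations of five bodies in the plane}, Ann. of Math. 176 (2012), 535--588.
\bibitem{AM} M.~F.~Atiyah and I.~G.~Macdonald, \emph{Introduction to Commutative Algebra}, Addison-Wesley, 1969.
\bibitem{Ax} J.~Ax, \emph{On Schanuel's conjectures}, Ann. of Math. 93 (1971), 252--268.
\bibitem{BSS} S.~Burgdorf, C.~Scheiderer and M.~Schweighofer, \emph{Pure states, nonnegative polynomials and sums of squares}, Comment. Math. Helv. 87 (2012), 113--140.
\bibitem{CCKS} A.~R.~Calderbank, P.~J.~Cameron, W.~M.~Kantor and J.~J.~Seidel, \emph{$\mathbb Z_4$-Kerdock codes, orthogonal spreads, and extremal Euclidean line-sets}, Proc. London Math. Soc. 75 (1997), 436--480.
\bibitem{Chazy} J.~Chazy, \emph{Sur certaines trajectoires du probl\`eme des $n$ corps}, Bull. Astron. 35 (1918), 321--389.
\bibitem{CT} Z.~Chen and Z.~Tong, \emph{Finiteness of planar central configurations of five bodies for all positive masses: On Smale's sixth problem}, arXiv:2610.16107.
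\bibitem{vdD} L.~van den Dries, \emph{Tame Topology and O-minimal Structures}, Cambridge University Press, 1998.
\bibitem{ET} M.~Einsiedler and S.~Tuncel, \emph{When does a polynomial ideal contain a positive polynomial?}, J. Pure Appl. Algebra 164 (2001), 149--152.
\bibitem{Hampton} M.~Hampton, \emph{Planar $N$-body central configurations with a homogeneous potential}, arXiv:1810.13011.
\bibitem{HM} M.~Hampton and R.~Moeckel, \emph{Finiteness of relative equilibria of the four-body problem}, Invent. Math. 163 (2006), 289--312.
\bibitem{LL} K.~Liu and Y.~Liu, \emph{Finiteness of planar central configurations of five bodies with positive masses}, arXiv:2610.28168.
\bibitem{LLspace} K.~Liu and Y.~Liu, \emph{Finiteness of Dziobek central configurations in the Newtonian five-body problem}, arXiv:2610.32751.
\bibitem{LLgeneric} K.~Liu and Y.~Liu, \emph{Generic finiteness of planar central configurations in the Newtonian $N$-body problem}, arXiv:2612.21783.
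\bibitem{Moeckel} R.~Moeckel, \emph{Generic finiteness for Dziobek configurations}, Trans. Amer. Math. Soc. 353 (2001), 4673--4686.
\bibitem{NWW} J.~Natrup, Q.~Wang and Y.~Wang, \emph{Finiteness of non-degenerate central configurations of the planar $n$-body problem with a homogeneous potential}, arXiv:2502.20228.
\bibitem{Nurowski} P.~Nurowski, \emph{Continuous families of central configurations for even-power homogeneous potentials}, arXiv:2610.04136.
\bibitem{Paley} R.~E.~A.~C.~Paley, \emph{On orthogonal matrices}, J. Math. and Phys. 12 (1933), 311--320.
\bibitem{Polya} G.~P\'olya, \emph{\"Uber positive Darstellung von Polynomen}, Vierteljschr. Naturforsch. Ges. Z\"urich 73 (1928), 141--145.
\bibitem{Roberts} G.~E.~Roberts, \emph{A continuum of relative equilibria in the five-body problem}, Phys. D 127 (1999), 141--145.
\bibitem{Rosenlicht} M.~Rosenlicht, \emph{On Liouville's theory of elementary functions}, Pacific J. Math. 65 (1976), 485--492.
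\bibitem{SV} A.~N.~Sergeev and A.~P.~Veselov, \emph{Deformed quantum Calogero--Moser problems and Lie superalgebras}, Comm. Math. Phys. 245 (2004), 249--278.
\bibitem{Smale} S.~Smale, \emph{Mathematical problems for the next century}, Math. Intelligencer 20 (1998), no.~2, 7--15.
\bibitem{Tomar5} T.~S.~Tomar, \emph{Smale's sixth problem for five bodies in the plane, with a proof formalized in Lean}, arXiv:2610.13100.
\bibitem{Tomar6} T.~S.~Tomar, \emph{Finiteness of central configurations of six bodies in the plane for all positive masses}, arXiv:2612.44272.
\bibitem{Wilkie} A.~J.~Wilkie, \emph{Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}, J. Amer. Math. Soc. 9 (1996), 1051--1094.
\bibitem{Wintner} A.~Wintner, \emph{The Analytical Foundations of Celestial Mechanics}, Princeton University Press, 1941.
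\end{thebibliography}
\end{document}
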